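# Reflection groups in hyperbolic spaces over $\mathbb Z[1/2]$ and the density of Coxeter polyhedra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We continue the study of finiteness and extension theorems for hyperbolic reflection groups carried out in Nikulin's paper [15], without the assumption of integrality.

We show that for $4\le n\le 9$, any finite family of pairwise disjoint closed balls in the sphere at infinity of hyperbolic $n$-space is cut off, after an arbitrarily small perturbation, by facets of a Coxeter polyhedron of finite volume. No perturbation is needed if the unit normals have coordinates in $\mathbb Z[1/2]$. The dihedral angles are $\pi/2$ and $\pi/4$, and for $n=4,5$ they can all be made right.

It follows that in these dimensions reflection groups of finite covolume have arbitrarily short closed geodesics, and that Coxeter polyhedra cannot all be glued from any finite list of pieces.

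## §0. Introduction

In [15], Nikulin carried his finiteness theorem for reflective hyperbolic lattices over from elliptic to parabolic reflection groups. He also proved an extension theorem [15, Theorem 1.4.7]: the simple roots of a finitely generated reflection group of a lattice are among the simple roots of a group of restricted arithmetic type. The fundamental polyhedron of the larger group may have infinite volume. Here we ask what becomes of these two statements when integrality is dropped.

By Nikulin [16] and Agol, Belolipetsky, Storm and Whyte [2], there are finitely many maximal arithmetic reflection groups up to conjugacy. So every arithmetic Coxeter polyhedron is glued from copies of one of finitely many polyhedra. In dimensions $n\ge4$, the infinite families of non-arithmetic Coxeter polyhedra known to us are also glued from finitely many pieces (see [6], [12] and the references there). For compact polyhedra, a finiteness question in this spirit was posed by Felikson and Tumarkin [11, Question 8.2]. One could hope to classify all Coxeter polyhedra of finite volume by such a list.

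We show that this is impossible for $4\le n\le9$. We prove an extension theorem over $\mathbb Z[1/2]$ in which the enlarged polyhedron has finite volume (Sect. 1.1). It implies that *every polyhedron bounded by pairwise divergent hyperplanes is a limit of Coxeter polyhedra of finite volume* (Sect. 2.1).

We deduce that reflection groups of finite covolume have arbitrarily small systole (Sect. 2.2). For $n=3$ this is shown by the Löbell polyhedra [5]. As far as we know, it was open for every $n\ge4$. The non-existence of a finite list of pieces is proved in Sect. 2.3.

The construction takes place on the sphere at infinity. We cut the sphere into regions, attach a unimodular lattice to each region, and cover the region by small balls coming from the unit vectors of its lattice. The border between two regions is covered by balls whose reflections preserve both lattices. Such a border can be made arbitrarily thin, so the lattice can change any number of times in a given ring. The supply of small balls comes from a Weyl vector of square $n-9$. In the terminology of [15], we use elliptic reflection groups for $n\le8$ and a parabolic one for $n=9$.

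In dimension three, density theorems of this kind go back to Brooks [8], whose method of quasiconformal deformation is special to that dimension. The completion of a polyhedron by distant walls of a right-angled tessellation is Scott's idea [18]. Hyperbolic *manifolds* with short geodesics were constructed by Agol [1] and by Belolipetsky and Thomson [4]. They pass to finite covers, which do not remain reflection orbifolds.

## §1. An extension theorem for reflection groups over $\mathbb Z[1/2]$

### 1.1. Coxeter sets and the statement of the theorem

Throughout, $4\le n\le9$. We consider the lattice $M=\mathbb Ze_0\oplus\dots\oplus\mathbb Ze_n$ with the form
$$S(x,y)=-x_0y_0+x_1y_1+\dots+x_ny_n .\tag{1.1.1}$$
Let $V^+$ be the half of the cone $S(x,x)<0$ containing $e_0$, and let $O_+(M)$ be the group of automorphisms of $M$ preserving it. Put $M[1/2]=M\otimes\mathbb Z[1/2]$.

The hyperbolic space is $\mathcal L=V^+/\mathbb R_{++}$. We identify its boundary $\mathcal L_\infty$ with the unit sphere in the hyperplane $x_0=1$. A point of $\mathcal L_\infty$ is *rational* if its coordinates are rational.

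A vector $\alpha$ of positive square defines a reflection $s_\alpha$ and a closed *cap*
$$B_\alpha=\{z\in\mathcal L_\infty\mid S(z,\alpha)\ge0\}.$$
The boundary of $B_\alpha$ is called the *sphere* of $\alpha$. We put
$$[\alpha,\beta]=S(\alpha,\beta)\big/\sqrt{S(\alpha,\alpha)S(\beta,\beta)}$$
and use three elementary facts.

- If $B_\alpha\cap B_\beta=\emptyset$, then $[\alpha,\beta]<-1$.
- If $[\alpha,\beta]\ge1$, then one of the caps contains the other.
- If the two spheres meet, then $|[\alpha,\beta]|\le1$, with equality only when they are tangent or equal.

Let
$$I=\{0,-1/\sqrt2\}\cup(-\infty,-1].\tag{1.1.2}$$
A finite set $P$ of vectors of positive square is a *Coxeter set* if $[\alpha,\beta]\in I$ for distinct $\alpha,\beta\in P$, and some $o\in V^+$ satisfies $S(o,\alpha)<0$ for all $\alpha\in P$. In this case
$$\mathcal M(P)=\{x\in\mathcal L\mid S(x,\alpha)\le0\ \text{ for all }\alpha\in P\}$$
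is a Coxeter polyhedron with dihedral angles $\pi/2$ and $\pi/4$. It is a fundamental polyhedron of the discrete group generated by the $s_\alpha$ (see [21]). Every $\alpha\in P$ gives a facet, since the projection of $o$ to $\alpha^\perp$ satisfies all the other inequalities strictly.

**Lemma 1.1.1.** *If the caps of a Coxeter set $P$ cover $\mathcal L_\infty$, then $\mathcal M(P)$ has finite volume.*

*Proof.* Suppose that the cone $\{x\mid S(x,P)\le0\}$ contains a point $x\notin\overline{V^+}$. The segment $[o,x)$ then contains a point $y\in\partial V^+$ with $S(y,\alpha)<0$ for all $\alpha\in P$. This gives an uncovered point of $\mathcal L_\infty$. So the cone lies in $\overline{V^+}$, and $\mathcal M(P)$ is the convex hull of finitely many points of $\mathcal L\cup\mathcal L_\infty$. ∎

Our main result is the following.

**Theorem 1.1.2.** *Let $4\le n\le9$ and $\varepsilon>0$. Let $\delta_1,\dots,\delta_k\in M[1/2]$ be vectors of square $1$ with pairwise disjoint caps. Then there is a Coxeter set $P\subset M[1/2]$, consisting of vectors of squares $1$ and $2$ and containing $\delta_1,\dots,\delta_k$, such that:*

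*(a) $\mathcal M(P)$ has finite volume;*

*(b) all caps of $P$ other than the $B_{\delta_i}$ have diameter less than $\varepsilon$;*

*(c) the facet of each $\delta_i$ is orthogonal to all adjacent facets.*

*For $n=4,5$ one can also arrange that $\mathcal M(P)$ is right-angled.*

The proof is given in Sect. 1.4, after the preparations of Sects. 1.2 and 1.3.

### 1.2. Right-angled systems and the Weyl vector

Let $z$ be a rational point and $c\in M$ the primitive vector on its ray. We identify $\mathcal L_\infty\setminus\{z\}$ with the Euclidean space
$$\mathcal E_z=\{y\mid S(y,y)=0,\ S(y,c)=-1\},\qquad |y-y'|^2=S(y-y',y-y').$$

If $S(\alpha,c)=0$, then $B_\alpha$ is a half-space of $\mathcal E_z$ together with $z$. As $m\to+\infty$, the parallel half-spaces $B_{\alpha+mc}$ leave every bounded set.

If $S(t,t)=1$ and $S(t,c)=-h<0$, then
$$B_t\text{ is the ball of radius }1/h\text{ with centre }t/h+c/(2h^2).\tag{1.2.1}$$
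Indeed, denoting this centre by $p$, we have $S(y,t)=\frac1{2h}-\frac h2|y-p|^2$.

**Definition 1.2.1.** A *right-angled system* is a set $R=-R$ of vectors of positive square such that $[\alpha,\beta]=0$ or $|[\alpha,\beta]|\ge1$ for all $\alpha,\beta\in R$.

It is *full at $z$* if $R\cap c^\perp$ spans the real space $c^\perp/\mathbb Rc$ and is invariant under translation by some non-zero multiple of $c$.

A *box at $z$* is a set of $2(n-1)$ vectors in $c^\perp$ whose caps are the outer half-spaces of the facets of a rectangular parallelepiped in $\mathcal E_z$. The caps of a box cover a neighbourhood of $z$.

**Lemma 1.2.2.** *Let $R$ be full at $z$, and let $A\subset R\cap c^\perp$ be a Coxeter set, possibly empty. Then $A$ can be completed to a box in $R$ so that the added caps lie in any prescribed neighbourhood of $z$.*

*Proof.* Any two hyperplanes of $\mathcal E_z$ defined by $R\cap c^\perp$ are parallel or orthogonal. So in suitable Cartesian coordinates all these caps have the form $\pm y_j\ge\mathrm{const}$. All $2(n-1)$ directions occur, with arbitrarily large constants.

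The set $A$ contains at most one cap of each direction. Two opposite caps of $A$ are disjoint: the sum of their normalized vectors is a multiple of $c$, and this multiple is positive because both vectors are negative on $o$. It remains to add a distant cap for each missing direction. ∎

For a lattice $L$, let $T(L)$ be the set of its vectors of square $1$. If $L$ is integral, $T(L)$ is a right-angled system.

**Lemma 1.2.3.** *Let $W\subset O_+(M)$ be a reflection group with a fundamental polyhedron $\Delta$ of finite volume, and let $T_0=-T_0\subset T(M)$ be $W$-invariant. Suppose that there is $0\ne\rho\in M$ with $S(\rho,\rho)\le0$ such that every facet of $\Delta$ has a normal vector in $T_0$ or in $\rho^\perp$. Then every irrational point is interior to arbitrarily small caps of $T_0$.*

*Proof.* Let $G$ be generated by the reflections in those facets of $\Delta$ which do not come from $T_0$. It fixes $\rho$. Put $C=\bigcup_{g\in G}g\Delta$.

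A point of $\Delta$ lying on no mirror of $T_0$ has its $W$-stabilizer in $G$, so it is interior to $C$. Hence the boundary of $C$ in $\mathcal L$ lies on mirrors of $T_0$. Consequently, each component of the complement of these mirrors is contained in some $wC$, $w\in W$.

All points at infinity of $\overline C$ are rational. For $S(\rho,\rho)<0$ this holds because $G$ is finite and the vertices of $\Delta$ are rational. For $S(\rho,\rho)=0$, place $\rho$ at infinity in the upper half-space model. Then $\Delta$ lies over a bounded set and $G$ is a discrete group of Euclidean motions. So the points in question are $\rho$ and the ideal vertices of the $g\Delta$.

Now draw a ray to an irrational point $z$ from a point $o$ lying on no mirror. It cannot end inside one component, so it crosses infinitely many mirrors. This gives infinitely many $t\in T_0$ with $S(o,t)<0<S(z,t)$. The mirrors are locally finite, so the diameters of these caps tend to zero. ∎

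**Proposition 1.2.4.** *(a) Every irrational point is interior to arbitrarily small caps of $T(M)$.*

*(b) At a rational point $z$, either $T(M)$ is full, or $n=9$ and the following three statements hold:*

- *no vector of $T(M)$ is orthogonal to $z$;*
- *$M$ contains a right-angled system of vectors of square $2$ which is full at $z$;*
- *the caps of $T(M)$ which are balls of radius $1$ in $\mathcal E_z$ cover $\mathcal E_z$, and their centres form a discrete set.*

In the second case of (b) we call $z$ *exceptional* for $M$.

*Proof.* (a) By Vinberg [20], for our values of $n$ the vectors
$$-e_n,\qquad e_{i+1}-e_i\ \ (1\le i<n),\qquad e_0+e_1+e_2+e_3\tag{1.2.2}$$
define a Coxeter simplex of finite volume. The first lies in $T(M)$. The others are orthogonal to
$$\rho=3e_0+e_1+\dots+e_n,\qquad S(\rho,\rho)=n-9\le0.\tag{1.2.3}$$
So Lemma 1.2.3 applies.

(b) The lattice $(M\cap c^\perp)/\mathbb Zc$ is positive definite and unimodular of rank $n-1\le8$. It is therefore $\mathbb Z^{n-1}$ or $E_8$ (see [9]). In the first case $T(M)$ is full at $z$.

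In the second case $M\cap c^\perp$ is even, so it contains no unit vector. It contains eight orthogonal vectors $r_i$ of square $2$, and the vectors $\pm r_i+mc$, $m\in\mathbb Z$, form a full system.

Choose $u\in M$ with $S(u,c)=-1$. Its square is odd because $M$ is odd. After adding a multiple of $c$, we may assume that it is $1$. The orthogonal complement of $u$ and $c$ in $M$ is $E_8$. The unit vectors $t$ with $S(t,c)=-1$ are
$$t=u+\lambda+\tfrac12S(\lambda,\lambda)c,\qquad\lambda\in E_8.$$
By (1.2.1), their caps are balls of radius $1$ centred at a copy of $E_8$. The covering radius of $E_8$ is $1$ (see [9]). ∎

### 1.3. Neighbouring lattices

Let
$$v=e_1+e_2+e_3+e_4,\qquad \tau(x)=s_v(x)=x-\tfrac12S(x,v)\,v .\tag{1.3.1}$$
Both $M$ and $\tau M$ contain the lattice $M_0=\{x\in M\mid S(x,v)\text{ is even}\}$. The next statement provides the borders mentioned in §0.

**Proposition 1.3.1.** *There is a right-angled system $R\subset M_0$, consisting of vectors of squares $1$ and $2$, such that:*

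*(a) every irrational point is interior to arbitrarily small caps of $R$;*

*(b) $R$ is full at every rational point lying on one of its spheres.*

*For $n=4,5$, the system $R_0=T(M_0)$ also has property (a).*

*Proof.* Consider the pairs of indices
$$\{1,2\},\ \{3,4\},\ \{0,5\},\ \{6,7\},\ \{8,9\}.$$
Let $K_n\subset M$ be given by the congruences $x_i\equiv x_j\pmod2$ for those pairs $\{i,j\}$ which lie in $\{0,\dots,n\}$. Then $K_n\subset M_0$. Let $R=R_n$ be the set of vectors of $K_n$ of square $1$ or $2$.

*Let $n$ be odd.* All products in $K_n$ are even, and $[M:K_n]=2^{(n+1)/2}$. Hence $(K_n,S/2)$ is unimodular. It is odd, since it contains $e_1+e_2$. An odd indefinite unimodular lattice is determined by its signature [9]. So $R_n$ is the image of $T(M)$ under a rational similarity of $S$, and everything follows from Proposition 1.2.4.

*Let $n$ be even.* Exactly one index $j$ is unpaired, and $S(x,y)\equiv x_jy_j\pmod 2$ on $K_n$. So a vector of square $2$ has even products with all of $K_n$. It follows that $R_n$ is right-angled.

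Regard $\mathcal L_\infty$ as the equator $x_{n+1}=0$ of the sphere at infinity in dimension $n+1\le9$. If the sphere of $r\in R_{n+1}$ meets the equator, then $|[r,e_{n+1}]|\le1$, and so $r_{n+1}\in\{0,\pm1\}$. The projection $r-r_{n+1}e_{n+1}$ then belongs to $R_n$, and its cap is the intersection of $B_r$ with the equator. This proves (a).

Conversely, every $r\in R_n$ is the projection of a vector of $R_{n+1}$, namely of $r$ or of $r+e_{n+1}$. So if a rational point $z$ lies on a sphere of $R_n$, then $R_{n+1}$ is full at $z$. Projecting, we see that $R_n\cap c^\perp$ spans $c^\perp/\mathbb Rc$. This set is invariant under translation by $2c$, which proves (b).

*Let $n=4$ or $5$.* We use the right-angled polyhedron of finite volume described in [17], [10]. Its facet vectors are
$$-e_i,\qquad e_0+e_i+e_j\quad(1\le i<j\le n),$$
together with $2e_0+e_1+\dots+e_5$ when $n=5$. Reflections in unit vectors act trivially on $M/2M$, so the reflection group of this polyhedron preserves $R_0$.

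The facet vectors outside $R_0$ are $-e_i$ with $i\le4$ and, when $n=5$, also $e_0+e_i+e_5$ with $i\le4$. They are orthogonal to $e_0$ if $n=4$, and to $e_0+e_5$ if $n=5$. So Lemma 1.2.3 applies. ∎

Let $\Gamma$ be the group generated by $O_+(M)$ and $\tau$. It preserves $M[1/2]$ and the set of rational points. The results of Sect. 1.2 therefore hold for every lattice $gM$, $g\in\Gamma$.

The next proof is a Lorentzian version of the familiar reduction of denominators for orthogonal matrices over $\mathbb Z[1/2]$; compare [3].

**Lemma 1.3.2.** *For every $\delta\in M[1/2]$ of square $1$, there is a chain of lattices $M=L_0,L_1,\dots,L_m$ with $\delta\in L_m$ and*
$$(L_j,L_{j+1})=(g_jM,\ g_j\tau M),\qquad g_j\in\Gamma.\tag{1.3.2}$$

*Proof.* It suffices to find $g\in\Gamma$ with $\delta\in gM$. Indeed, writing $g=\gamma_0\tau\gamma_1\cdots\tau\gamma_m$ with $\gamma_j\in O_+(M)$, we can take $g_j=\gamma_0\tau\cdots\tau\gamma_j$.

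By induction on the denominator of $\delta$, it suffices in turn to prove that every $y\in M$ with $S(y,y)\equiv0\pmod4$ can be moved into $2M$ by $\Gamma$. Let $p$ be the number of odd entries among $y_1,\dots,y_n$. Then $p\equiv y_0^2\pmod4$.

If $p\ge4$, a permutation and a change of sign make $y_1,\dots,y_4$ odd with sum $\equiv2\pmod4$. Then $\tau y\in M$, and $p$ decreases by $4$. Repeating this, we reach either $y\in2M$, or $p=1$ with $y_0$ odd.

In the latter case arrange that $y_4$ is odd, and reflect in $e_0+e_1+e_2+e_3$. This makes $y_0$ even and $p=4$. One more step of the first kind finishes the proof. ∎

### 1.4. Proof of Theorem 1.1.2

The closed half-spaces over the disjoint caps $B_{\delta_i}$ are disjoint. So there is $o\in V^+$ with $S(o,\delta_i)<0$ for all $i$. Call a set *small* if its diameter is less than $\varepsilon$. We decrease $\varepsilon$ so that $S(o,\alpha)<0$ whenever $B_\alpha$ is small.

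**Step 1. The borders.** Enlarge the $B_{\delta_i}$ to pairwise disjoint concentric caps. Choose a chain (1.3.2) for each $\delta_i$, say of length $m_i$. In the open ring around $B_{\delta_i}$, choose $m_i$ concentric spheres without rational points. This is possible because there are only countably many rational points.

These *border spheres* cut $\mathcal L_\infty$ into open regions $U$. We attach a lattice $L_U$ to each region: $M$ to the outer one, and the successive lattices of the $i$-th chain as we move inward to $B_{\delta_i}$. The two sides of a border sphere $\Sigma$ carry lattices $gM$ and $g\tau M$. Put $R_\Sigma=gR$. This system lies in both lattices.

By Proposition 1.3.1(a) and compactness, $\Sigma$ is covered by the interiors of finitely many small caps of $R_\Sigma$, each meeting $\Sigma$. We take them so small that they meet neither the $B_{\delta_i}$ nor the caps chosen for other border spheres. We discard every cap contained in another chosen cap.

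Let $P_1$ consist of the remaining vectors and the $\delta_i$. By the three facts of Sect. 1.1, it is a Coxeter set. Any two of its spheres which meet are orthogonal or tangent.

For a Coxeter set $P\supset P_1$, let $D(P)$ be the set of points interior to no cap of $P$. It is disjoint from the border spheres. For $z\in D(P)$ put
$$P_z=\{\alpha\in P\mid S(z,\alpha)=0\}.$$
The set $P=P_1$ satisfies

(A) $P_z\subset L_U$ for every region $U$ and every $z\in D(P)\cap U$.

A neighbourhood of $z\in D(P)\cap U$ is *suitable* if it is small, lies in $U$, and meets no cap of $P\setminus P_z$. All sufficiently small neighbourhoods are suitable.

**Step 2. The points of tangency.** We next achieve

(B) for every $z\in D(P)$, the set $P_z$ is a box or an orthogonal set.

Here an orthogonal set is a possibly empty set of pairwise orthogonal vectors.

We use the following operation of *closing*. Let $P$ satisfy (A), and let any two of its spheres which meet be orthogonal or tangent. Take a finite set $Z\subset D(P)$ of rational points, with pairwise disjoint suitable neighbourhoods $N_z$. Suppose that each $P_z$, $z\in Z\cap U$, is completed to a box by vectors of $L_U$ of square $1$ or $2$ whose caps lie in $N_z$. Denote the enlarged set by $P'$.

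A new cap made at $z$ meets only caps of the box at $z$. So $P'$ is again a Coxeter set with the two properties assumed of $P$, and $P'_z$ is that box. A new sphere made at $z$ can be tangent to another sphere of $P'$ only at $z$. Thus, for $y\in D(P')\setminus Z$, each new vector of $P'_y$ is orthogonal to all the other vectors of $P'_y$. In particular, $P'_y$ is orthogonal if $P_y$ is, and $P'_y=P_y$ if $P_y$ is a box.

Apply this to the points of $D(P_1)$ at which two spheres of $P_1$ are tangent. There are finitely many of them. Each is rational, being the radical of a rational plane. At such a point $z$ we have $(P_1)_z\subset R_\Sigma$ for one $\Sigma$. Proposition 1.3.1(b) and Lemma 1.2.2 let us complete it to a box in $R_\Sigma$.

We obtain a Coxeter set $P_2$ satisfying (A) and (B). Moreover, a non-empty set $(P_2)_z$ with $z\in U$ either equals some $\{\delta_i\}$ or lies in a single $R_\Sigma\subset L_U$.

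**Step 3. The filling.** Let $P\supset P_1$ be a Coxeter set of vectors of squares $1$ and $2$ satisfying (A) and (B). Let $F(P)$ be the set of vectors $t$ such that, for some region $U$,
$$t\in T(L_U),\quad B_t\subset U,\quad B_t\text{ is small},\quad [t,\alpha]\in I\ \text{ for all }\alpha\in P.\tag{1.4.1}$$
A point is *settled* for $P$ if it has a neighbourhood covered by finitely many caps of $P\cup F(P)$. The settled points form an open set.

**Lemma 1.4.1.** *If $z$ is not settled for $P$, then $z\in D(P)\cap U$ for some $U$, the point $z$ is exceptional for $L_U$, and $P_z$ is orthogonal.*

*Proof.* Points outside $D(P)$ are settled, and so are points at which $P_z$ is a box. Let $z\in D(P)\cap U$ be non-exceptional, with $P_z$ orthogonal. The reflections in $P_z$ generate a finite group $G$ fixing $z$. It preserves $L_U$, by (A) and because the squares are $1$ or $2$.

Choose a $G$-invariant suitable neighbourhood $N$. By Proposition 1.2.4 and Lemma 1.2.2, there are finitely many $t\in T(L_U)$ whose caps lie in $N$ and cover a neighbourhood of $z$. Replace each of them by
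$$t^*=t-\sum_{\alpha\in P_z,\ S(t,\alpha)>0}\frac{2S(t,\alpha)}{S(\alpha,\alpha)}\,\alpha .\tag{1.4.2}$$
Then $t^*\in Gt$, so $B_{t^*}\subset N$. For $\alpha\in P_z$, the number $S(t^*,\alpha)=-|S(t,\alpha)|$ is a non-positive integer, so $[t^*,\alpha]\in I$. The other caps of $P$ do not meet $N$. Hence $t^*\in F(P)$.

Finally, $t$ is a non-negative combination of $t^*$ and $P_z$, and therefore
$$B_t\subset B_{t^*}\cup\bigcup_{\alpha\in P_z}B_\alpha .$$
So $z$ is settled. ∎

For $n\le8$ there are no exceptional points, so every point is settled for $P_3:=P_2$.

**Step 4. The case $n=9$.** We first make an observation. Let $z$ be exceptional for $L_U$, and normalize $\mathcal E_z$ by means of $L_U$. Let $A\subset L_U$ be a box at $z$, or an orthogonal set of vectors orthogonal to $z$, with squares $1$ or $2$. Put
$$\Pi=\{y\in\mathcal E_z\mid S(y,A)\le0\}.$$

$(*)$ *Every exceptional point $y\in\Pi$ is interior to a ball $B_t$ of radius $1$, where $t\in T(L_U)$ and $[t,\alpha]\in I$ for all $\alpha\in A$.*

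Indeed, $y$ lies in one of the unit balls of Proposition 1.2.4(b). Being exceptional, it is not on the boundary of this ball. Take $y'$ in the interior of $\Pi$ and close to $y$, and let $p$ be a centre nearest to $y'$. Then $|p-y|<1$.

The set of centres is invariant under each $s_\alpha$, $\alpha\in A$. If $S(p,\alpha)>0$, then $s_\alpha p$ would be nearer to $y'$ than $p$. So $p\in\Pi$. By (1.2.1), the corresponding vector $t$ satisfies $S(t,\alpha)=S(p,\alpha)\le0$. These numbers are integers, which proves $(*)$.

Let $Z$ be the set of points not settled for $P_2$. It is compact. Take $z\in Z$ and a suitable neighbourhood $N$ of $z$. All unit balls sufficiently far out in $\mathcal E_z$ lie in $N$. By $(*)$ with $A=(P_2)_z$, every exceptional point $y\neq z$ of $D(P_2)$ sufficiently close to $z$ is interior to a cap of $F(P_2)$. By Lemma 1.4.1, $z$ is isolated in $Z$. Thus $Z$ is finite.

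We close $P_2$ at the points of $Z$. No $\delta_i$ belongs to $(P_2)_z$, since $z$ is exceptional. If $(P_2)_z$ is non-empty, we complete it in $R_\Sigma$. If it is empty, we use the full system of Proposition 1.2.4(b). We take the new caps so distant that
$$\text{every point of }\mathcal E_z\text{ within distance }4\text{ of a new cap made at }z\text{ lies in }N_z.\tag{1.4.3}$$
The resulting set $P_3$ satisfies (A) and (B).

Suppose that some point $y$ is not settled for $P_3$. By Lemma 1.4.1, $y\in D(P_3)\cap U$ is exceptional for $L_U$ and $(P_3)_y$ is orthogonal. Hence $y\notin Z$, that is, $y$ is settled for $P_2$. The caps of the orthogonal set $(P_2)_y$ do not cover a neighbourhood of $y$. So $y\in B_t$ for some $t\in F(P_2)$. Since $y$ is exceptional, it is interior to $B_t$.

As $y$ is not settled for $P_3$, we have $t\notin F(P_3)$. So $B_t$ meets a new cap made at some $z\in Z\cap U$. The point $z$ is not interior to $B_t$, since it is not settled for $P_2$. It is not on the boundary of $B_t$, since it is exceptional. By (1.2.1), $B_t$ is a ball of radius at most $1$ in $\mathcal E_z$. So $y$ is within distance $2$ of the new cap.

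Apply $(*)$ to $y$ and the box at $z$. We get a unit ball $B_{t'}$ with $y$ in its interior. It lies in $N_z$ by (1.4.3), so it meets no cap of $P_3$ outside the box. Hence $t'\in F(P_3)$ and $y$ is settled, a contradiction.

**Step 5. The conclusion.** In every case, all points are settled for $P_3$. By compactness there is a finite set $Q\subset F(P_3)$ such that the caps of $P=P_3\cup Q$ cover $\mathcal L_\infty$. We discard from $Q$ every vector whose cap lies in another cap of $Q$.

Two vectors of $Q$ from different regions have disjoint caps. Two from the same region have an integral product, which is not positive because their caps are not nested. Together with (1.4.1), this shows that $P$ is a Coxeter set.

Statement (a) follows from Lemma 1.1.1, and (b) holds by construction. The cap $B_{\delta_i}$ meets no other cap of $P_3$. For $t\in Q$ the number $[t,\delta_i]$ is rational, so it differs from $-1/\sqrt2$. This gives (c).

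For $n=4,5$, use $R_0$ in place of $R$ in Step 1. In Step 2, complete the boxes in $T(L_U)$, which is full at every rational point. Then all vectors of $P$ have square $1$, all the numbers $[\alpha,\beta]$ are rational, and $\mathcal M(P)$ is right-angled. ∎

## §2. Density of Coxeter polyhedra and its consequences

### 2.1. The density theorem

**Theorem 2.1.1.** *Let $4\le n\le9$ and $\varepsilon>0$, and let $B_1,\dots,B_k$ be arbitrary pairwise disjoint caps in $\mathcal L_\infty$. There is a Coxeter polyhedron of finite volume with $k$ facets whose caps are pairwise disjoint and $\varepsilon$-close to $B_1,\dots,B_k$, while the caps of all its other facets have diameter less than $\varepsilon$.*

*These $k$ facets are orthogonal to their neighbours. All dihedral angles are $\pi/2$ or $\pi/4$, and for $n=4,5$ they can all be made $\pi/2$.*

*Proof.* By Theorem 1.1.2, it suffices to show that the unit vectors of $M[1/2]$ are dense among all real unit vectors. For $c=e_0\pm e_n$ and $a$ in the span of $e_1,\dots,e_{n-1}$, consider the isometries
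$$x\mapsto x+S(x,c)\,a-S(x,a)\,c-\tfrac12S(a,a)S(x,c)\,c .\tag{2.1.1}$$
They form two opposite horospherical subgroups, which generate the identity component of $O(n,1)$. This component is transitive on unit vectors. When $a$ has coordinates in $\mathbb Z[1/2]$, the map (2.1.1) preserves $M[1/2]$. So the orbit of $e_1$ under the group generated by these maps is dense. ∎

By the Structure Theorem of Kontorovich and Nakamura [13], pairwise divergent facets of a Coxeter polyhedron of finite volume which are orthogonal to their neighbours give a crystallographic sphere packing. This packing is the orbit of their caps under the group generated by the remaining reflections. Thus we get

**Corollary 2.1.2.** *For $3\le d\le8$, every finite family of pairwise disjoint closed balls in the $d$-sphere becomes part of a crystallographic packing after an arbitrarily small perturbation.*

### 2.2. Reflection groups with short geodesics

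The *systole* of a discrete group of finite covolume is the least translation length of its loxodromic elements.

**Theorem 2.2.1.** *Let $4\le n\le9$. For every $q\in\mathbb Z[1/2]$ with $q>1$, there is a Coxeter polyhedron of finite volume in $\mathcal L$ with two facet hyperplanes at distance $\operatorname{arccosh}q$. Its reflection group preserves $M[1/2]$. For $n=4,5$ it can be taken right-angled.*

*In particular, reflection groups of finite covolume in $\mathcal L$ have arbitrarily small systole.*

*Proof.* Take
$$\delta_1=e_1,\qquad \delta_2=\tfrac{q^2}2\,e_0-q\,e_1+\big(\tfrac{q^2}2-1\big)e_2 .$$
Both vectors have square $1$, and $S(\delta_1,\delta_2)=-q$. Their sum lies in $V^+$, so their caps are disjoint. Apply Theorem 1.1.2. The element $s_{\delta_1}s_{\delta_2}$ has translation length $2\operatorname{arccosh}q$. ∎

**Remark 2.2.2.** These groups are quasi-arithmetic over $\mathbb Q$. For $q=1+2^{-m}$, $m\ge2$, they are not arithmetic, because Vinberg's criterion [19] would require $4q^2$ to be an integer.

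The commensurator of a non-arithmetic lattice is again a lattice [14]. So the systole is bounded below within each of their commensurability classes, as noted in [4], [5]. Our groups therefore fall into infinitely many classes. For $4\le n\le 9$, this also settles the question of whether quasi-arithmetic reflection groups form finitely many commensurability classes (see [7, Question 7.5], [6], [12]).

### 2.3. There is no finite list of pieces

Let $\mathcal Q$ be a finite set of finite-sided convex polyhedra of finite volume in $\mathcal L$. They need not be Coxeter polyhedra. We say that $\mathcal M$ is *glued from* $\mathcal Q$ if it is a finite union of *tiles* congruent to members of $\mathcal Q$, any two of which are disjoint or meet in a common proper face.

**Theorem 2.3.1.** *Let $4\le n\le9$. For every finite set $\mathcal Q$, there is a Coxeter polyhedron of finite volume in $\mathcal L$ which is not glued from $\mathcal Q$. For $n=4,5$ it can be taken right-angled.*

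This follows from Theorem 2.2.1 and the next lemma.

**Lemma 2.3.2.** *There is $\eta=\eta(\mathcal Q)>0$ such that any two divergent facet hyperplanes of a Coxeter polyhedron $\mathcal M$ glued from $\mathcal Q$ are at distance at least $\eta$.*

*Proof.* The solid angles of tiles at points of $\mathcal L$ are bounded below. So the number of tiles containing a given point is bounded. Any two of them are joined by a chain of such tiles in which consecutive tiles share a facet. A facet has a finite group of symmetries, since it has finite volume and dimension at least $2$. Thus two intersecting tiles have only finitely many possible relative positions. Call the set of tiles meeting a tile $Q$ the *corona* of $Q$. Up to isometry, there are finitely many possible coronas.

In each member of $\mathcal Q$, choose disjoint open horoball neighbourhoods of the ideal vertices, each meeting only faces through its vertex. Call them *horns*, and call the compact remainder the *body*. By the finiteness just proved, we can shrink the horns so that intersecting horns of two tiles always have the same ideal vertex.

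Choose $\eta_1>0$ less than the distance from the body of any tile $Q$ to any face of a tile of its corona which is disjoint from $Q$. A segment in $\mathcal M$ of length less than $\eta_1$ which meets the body of $Q$ meets only tiles of the corona. Otherwise it would meet the common face of a tile in the corona and a tile outside it, and this face is disjoint from $Q$.

Choose $\eta_2>0$ less than all positive distances between facet hyperplanes of tiles in one corona. Put $\eta=\min(\eta_1,\eta_2)$.

Let $\alpha,\beta$ be the unit vectors of two divergent facets of $\mathcal M$, and put $q=-S(\alpha,\beta)$. The ends of their common perpendicular $\gamma$ are represented by $\beta+q\alpha$ and $\alpha+q\beta$. These vectors have non-positive products with all facet vectors, so $\gamma\subset\mathcal M$. Each end lies on a facet of a tile contained in the corresponding hyperplane.

Suppose that $\gamma$ meets no body. Then its intersection with each tile lies in one horn, and by connectedness all these horns have the same ideal vertex. Both hyperplanes pass through this vertex, which contradicts their divergence.

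So $\gamma$ meets a body. If its length is less than $\eta_1$, both hyperplanes are facet hyperplanes of tiles in one corona, and its length exceeds $\eta_2$. ∎

### 2.4. A comment on the limits of the method

The restriction $n\le9$ comes from (1.2.3). In the terminology of [15], the vector $\rho/2$ is a lattice Weyl vector of the group generated by the reflections in $T(M)$. This group is elliptic for $n\le8$ and parabolic for $n=9$. For $n\ge10$ the square of $\rho$ is positive, and Lemma 1.2.3 no longer applies.

We do not know whether Theorem 2.1.1 holds for any $n\ge10$. Nor does our method give compact polyhedra, so the question of [11] in its original compact form is not decided here.
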